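\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,natbib,times}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Real}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Sharp Threshold for Memory-limited Spike Detection with Application in Monitoring Data Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many samples a one-pass algorithm with $S$ bits of memory needs to detect a rank-one spike of strength $\lambda$ in a $d$-dimensional Gaussian covariance. For memory between nearly linear and $d^{2-c}$, we prove that the threshold is $(d/2\lambda^2)\log(d^2/S)$, including the constant. Below it, no algorithm does asymptotically better than guessing. Above it, a two-stage projection test has vanishing errors. The threshold exceeds the Baik--Ben Arous--P\'ech\'e threshold by a logarithmic factor, yet at this sample size the spike direction still cannot be estimated with $S$ bits. We also obtain the first-order optimal delay of memory-limited subspace change-point detection.
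\end{abstract}

\section{INTRODUCTION}

Deciding whether high-dimensional observations contain a common signal is a basic task in array processing, factor analysis and process monitoring. The standard tests use the spectrum of the sample covariance matrix, which takes about $d^2$ numbers to store. Streaming methods keep only a few vectors and discard each observation after use. It is natural to ask what this saving costs in sample size.

The \emph{spiked covariance} model \citep{johnstone} makes the question precise. With unlimited memory, a spike of strength $\lambda$ can be detected and estimated once the sample size exceeds $d/\lambda^2$ by a constant factor \citep{bbp,paul}. The known guarantees for streaming principal component analysis (PCA) need an extra factor $\log d$. A test does not have to locate the spike, so it might avoid this factor. We show that it cannot, and we determine the exact cost.

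Our main results are the following.
\begin{itemize}
\item We give a test that uses $S$ bits and succeeds with $(1+o(1))n_*$ samples, where $n_*=(d/2\lambda^2)\log(d^2/S)$.
\item We prove that with $(1-\delta)n_*$ samples, the final state of \emph{every} $S$-bit algorithm has asymptotically the same law with and without the spike.
\item We show that limited memory separates detection from estimation: just above $n_*$, no $S$-bit estimator has nonvanishing correlation with the spike.
\item We find the optimal worst-case delay for detecting an emerging spike with $S$ bits, over a wide range of false-alarm constraints.
\end{itemize}

A bound on the total information about the spike does not give the threshold. That approach rules out detection only while the information is below about $\sqrt d$, whereas the algorithm can hold about $\sqrt S$ nats before it detects anything. We therefore track information about \emph{noisy copies} of the spike, at all noise levels simultaneously.

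\subsection{Related Work}

\citet{omh} determined the power of sphericity tests with unrestricted memory, and \citet{perry} developed conditioned second-moment arguments for spiked models. Streaming PCA goes back to \citet{oja}. Guarantees with a logarithmic factor were proved by \citet{mcj} and \citet{jain}. Logarithmic lower bounds are known for restricted methods, namely online stochastic gradient descent \citep{bgj} and matrix--vector queries \citep{ser}. Lower bounds for arbitrary memory-limited algorithms cover sparse correlations \citep{ds}, tensor PCA \citep{dh} and adversarial streams \citep{px}. We know of no earlier superlinear sample lower bound for detecting a dense spike with $S\ge d$ bits.

For change-point detection, \citet{xxm} and \citet{lee} score observations by their projection onto a subspace estimated from disjoint data. The second stage of our test uses this device, and rotational invariance then gives an exact null law.

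The lower bound draws on several known ideas. Following a weighted second moment along a stream by hypercontractivity comes from \citet{kk}. Transport inequalities were used for converses by \citet{marton} and \citet{pw}. Gaussian side information and replica overlaps are standard in the study of spiked models \citep{lm}.

\section{PROBLEM SETUP}

Fix $\lambda>0$. We observe independent vectors $x_1,\dots,x_n\in\Real^d$ and test
\[
H_0:\ x_i\sim N(0,\sigma^2I)\qquad\text{against}\qquad H_1:\ x_i\sim N\big(0,\sigma^2(I+\lambda uu^T)\big).
\]
The unit vector $u$ and the noise level $\sigma^2\in[1/2,2]$ are unknown.

An \emph{$S$-bit algorithm} maintains a state $Z_i\in\{0,1\}^S$. The state $Z_i$ is an arbitrary measurable function of $i$, $Z_{i-1}$, $x_i$ and a random seed independent of the data. The decision depends on $Z_n$ and the seed. There is no limit on computation.

\begin{assumption}\label{ass}
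As $d\to\infty$, we have $c_0d\log^4d\le S\le d^{2-c_0}$ for a fixed $c_0>0$.
\end{assumption}

We impose Assumption~\ref{ass} throughout and write
\[
L=\log d,\qquad n_*=\frac{d}{2\lambda^2}\log\frac{d^2}{S}.
\]
Positive constants $c,C$ may change between lines. They depend only on $\lambda$, $c_0$ and a fixed accuracy $\delta\in(0,1)$. All bounds are for large $d$.

\section{TWO-STAGE PROJECTION TEST}\label{sec:test}

Let $r=\lfloor S/(C_0dL)\rfloor$ for a large constant $C_0$, and let
\[
n_1=\Big\lceil \frac d{\lambda^2}\Big(\frac12\log\frac dr+3\log L\Big)\Big\rceil .
\]

\paragraph*{Subspace stage.} Use one observation $x_0$ to set $\eta=\lambda/|x_0|^2$. Draw a uniformly random $V_0\in\Real^{d\times r}$ with orthonormal columns, and run Oja's iteration
\[
V_i=(I+\eta x_ix_i^T)V_{i-1},\qquad i=1,\dots,n_1.
\]
Let $\hat U$ be an orthonormal basis of an $r$-dimensional space containing the range of $V_{n_1}$.

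\paragraph*{Projection stage.} Over the next $d$ observations, accumulate
\[
W=\sum_i(\hat U^Tx_i)(\hat U^Tx_i)^T,\qquad E=\sum_i|x_i|^2 .
\]
Reject $H_0$ if $\lambda_{\max}(W)>(1+6\sqrt{r/d})\,E/d$.

Stored numbers are rounded to multiples of $d^{-C_1}$, for a large constant $C_1$. The test accepts $H_0$ if any of them exceeds $d^{C_1}$ in absolute value. For suitable $C_0$ it uses at most $S$ bits.

The first stage raises $|\hat U^Tu|^2$ from about $r/d$ to slightly above $\sqrt{r/d}$. This is still a vanishing overlap, but it suffices for the second stage.

\section{THEORETICAL ANALYSIS}

\subsection{Detection Threshold}

\begin{thm}[Achievability]\label{thm:up}
The test of Section~\ref{sec:test} uses $n_*+O(d\log L)$ samples. Its false-alarm probability is at most $2e^{-r}$, and its power tends to one, uniformly in $u$ and $\sigma$.
\end{thm}

\begin{thm}[Converse]\label{thm:low}
Let $n\le(1-\delta)n_*$. Compare the following two models:
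\begin{enumerate}
\item[(i)] $u$ is uniform on the unit sphere and, given $u$, the data are i.i.d.\ $N(0,I+\lambda uu^T)$;
\item[(ii)] the data are i.i.d.\ $Q_0=N(0,(1+\lambda/d)I)$.
\end{enumerate}
The total variation distance between the two laws of $(Z_n,\text{seed})$ tends to zero, uniformly over all $S$-bit algorithms.
\end{thm}

Thus the minimax sum of the two error probabilities tends to one below $n_*$ and to zero above it. For $S=d^\alpha$ with $1<\alpha<2$, the threshold is $(1-\alpha/2)\,d\log d/\lambda^2$.

\subsection{Information in the Memory}\label{sec:info}

We now state the four lemmas behind Theorem~\ref{thm:low}. We condition on the seed, so the algorithm is deterministic. Put
\[
R=S/d,\qquad \theta=\frac{\lambda}{1+\lambda},\qquad m=\Big\lfloor\frac d{\lambda^2L}\Big\rfloor,\qquad \eps=\frac{\lambda^2m}d\sim\frac1L .
\]
The spike $y=\sqrt d\,u$ has the uniform law $\omega$ on the sphere $\Sph$ of radius $\sqrt d$. The overlap of two points is $q=y\cdot y'/d$. We write $\Gamma$ for standard Gaussian measure in any dimension.

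\paragraph*{Blocks and messages.} Split the stream into blocks $X\in\Real^{m\times d}$, and set
\[
D=\theta X^TX/d,\qquad \Omega=\{\|X\|\le\sqrt d+2(1+\sqrt\lambda)\sqrt m\}.
\]
The probability of $\Omega$ does not depend on $y$ and is at least $1-2e^{-m/2}$. On $\Omega$ we have $0\preceq D\preceq(\theta+o(1))I$. Let $P_y$ be the law of a block given $y$ and $\Omega$, and let $\bar P=\int P_y\,\omega(dy)$. The posterior of $y$ given one block is
\[
\mu_X(dy)\propto e^{y^TDy/2}\,\omega(dy).
\]
Since $0\le y^TDy\le d$,
\begin{equation}\label{eq:crude}
e^{-d/2}\le d\mu_X/d\omega\le e^{d/2},\qquad \bar P\le e^d\,\Gamma .
\end{equation}

A \emph{message} is a function of $X$ with at most $2^S$ values. For a value $a$, let $\ell_a(y)=P_y(a)/\bar P(a)$. Call $a$ \emph{common} if $\bar P(a)\ge2^{-S}e^{-2d}$, and \emph{rare} otherwise. The rare values have total probability at most $e^{-2d}$ under $\bar P$, and at most $e^{-d}$ under any $P_y$.

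\paragraph*{Noisy copies.} For $s\in[0,1)$, a noisy copy of $y$ is $w=\sqrt s\,y+\sqrt{1-s}\,z$, with $z\sim\Gamma$ independent of everything else. If $y$ has a finite measure $\nu$ as its distribution, let $p_s\nu$ be the resulting density of $w$ with respect to $\Gamma$. Define
\begin{equation}\label{eq:mehler}
N_s(\nu)=\int(p_s\nu)^2d\Gamma=\iint M_s\,d\nu\,d\nu,
\end{equation}
where Mehler's formula gives
\[
M_s(y,y')=(1-s^2)^{-d/2}\exp\Big\{\frac{2s\,y\cdot y'-s^2|y|^2-s^2|y'|^2}{2(1-s^2)}\Big\}.
\]
The quantity $N_s(\nu)$ is nondecreasing in $\nu$ and in $s$. On the sphere, $M_s=(1-s^2)^{-d/2}\exp\{d(sq-s^2)/(1-s^2)\}$.

\begin{lem}[One message]\label{lem:one}
Fix $\beta$ with $1/(1+2\lambda)<\beta<\min\{1,1/(2\lambda)\}$. There is a constant $s_1\in(0,1/4)$ such that every common value $a$ satisfies
\[
\text{\rm(i)}\ \int\ell_a^{1+\beta}d\omega\le e^{CR},\qquad
\text{\rm(ii)}\ N_s(\ell_a\omega)\le d^Ce^{CRs^2}\quad(0\le s\le s_1).
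\]
\end{lem}

Let $\Pi_j$ be the list of states at the ends of the first $j$ blocks. Given $\Pi_j$, any state reached during block $j+1$ is a message. Let $Q$ be the law of $\Pi_j$ when the blocks are i.i.d.\ $\bar P$, and let $g_j(y)$ be the product of the $j$ corresponding factors $\ell_a(y)$. When $y\sim\omega$ and the blocks are i.i.d.\ $P_y$, the law of $(y,\Pi_j)$ is $g_j\,(\omega\otimes Q)$. Under this law, put $K_j=\E\log g_j(y)$.

\begin{lem}[Total information]\label{lem:K}
There is a constant $\varkappa\in(1,2)$ such that $I(y;\Pi_j)\le K_j\le CRL\,e^{\varkappa\eps j}$ for all $j$.
\end{lem}

\begin{remark}[Detection without estimation]
Choose $\delta'>0$ with $\varkappa(1+\delta')<2$. After $(1+\delta')n_*$ samples, Lemma~\ref{lem:K} gives $I(y;\Pi_j)=o(d)$. Conditioning the blocks on $\Omega$ changes probabilities by $o(1)$. By Fano's inequality, every unit-vector estimate $\hat u$ computed from the memory satisfies $\hat u\cdot u\to0$ in probability. At the same sample size, the test of Theorem~\ref{thm:up} succeeds.
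\end{remark}

The next lemma says that one block multiplies the effective parameter $s$ by about $1+\eps$. Put $s_*=L^{-3}$.

\begin{lem}[Replica overlap]\label{lem:rep}
Let $s\le s_*$. Draw $y^*\sim\omega$, a block $X\sim P_{y^*}$, and a noisy copy $w$ of $y^*$. Let $y,y'$ be independent draws from the posterior given $(w,X)$. With $s'=(1+(1+\delta/4)\eps)s$, their overlap satisfies
\[
U(x):=\P(|q|\ge x)\le Ce^{-cd(x-s')_+^2}+e^{-d/L^5},\qquad x\ge0 .
\]
\end{lem}

Now let $n\le(1-\delta)n_*$ and $T=\lceil n/m\rceil\le L^2$. Define
\[
k_j=RL^4e^{2\eps j},\qquad A_j=RL^{11}e^{2(1+\delta)\eps j}.
\]
Since $A_T\le CL^{11}d\,(R/d)^{\delta^2}$, there is a constant $\tau\in(0,1/4]$ with
\begin{equation}\label{eq:AT}
k_T\le A_T\le d^{1-\tau}.
\end{equation}
Say that $(y,\Pi_j)$ \emph{survives} if all $j$ message values are common and $g_i(y)\le e^{k_i}$ for all $i\le j$. Let $\nu_j=g_j\mathbf 1\{\text{survival}\}\,\omega$. This measure depends on $\Pi_j$, is even, and satisfies $\nu_j\le e^{k_j}\omega$.

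\begin{lem}[Propagation]\label{lem:prop}
There is a constant $C_2$ such that the following holds with $b_j=C_2(j+1)L$. For $j<T$, any message of block $j+1$ chosen as a function of $\Pi_j$, and all $s\le s_1$,
\[
\mathcal N(s):=\E_Q\sum_{a\ \mathrm{common}}\bar P(a)\,N_s(\ell_a\nu_j)\le\exp(b_{j+1}+A_{j+1}s^2).
\]
\end{lem}

The coefficient of $s^2$ starts near $S/d$ and grows at rate $2\lambda^2/d$ per sample. It reaches $d$ after about $n_*$ samples, which explains the threshold.

\section{APPLICATION TO CHANGE-POINT DETECTION}

Suppose that the observations are $N(0,I)$ up to an unknown time $t$ and $N(0,I+\lambda uu^T)$ afterwards. The noise level is now known. An $S$-bit algorithm raises an alarm at a time $\mathcal T$ determined by its state. Its worst-case delay, in the sense of \citet{lorden}, is
\[
\mathcal D(\mathcal T)=\sup_{u}\,\sup_{t\ge0}\,\operatorname*{ess\,sup}\E_{t,u}\big[(\mathcal T-t)^+\mid x_1,\dots,x_t\big].
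\]

\begin{cor}[Optimal delay]\label{cor}
Suppose $2\log d\le\log\gamma\le S/(d\log^2d)$. Among $S$-bit algorithms with average run length $\E_\infty\mathcal T\ge\gamma$,
\[
\inf\mathcal D(\mathcal T)=(1+o(1))\,\frac d{2\lambda^2}\log\frac{d^2}S .
\]
\end{cor}

In this range the first-order delay depends on the memory and not on $\gamma$. It is approached by running staggered copies of the two-stage test in parallel.

\section{CONCLUSION}

We determined the sample threshold for one-pass detection of a covariance spike with subquadratic memory, and the corresponding change-point delay. Our results concern one spike of fixed strength and one pass over the data. They do not describe the critical window, several spikes, or memory of order $d^{2-o(1)}$.

\appendix
\section{PROOFS}

We use the following standard facts. References for (F1)--(F3) are in \citet{bgl}.
\begin{enumerate}
\item[(F1)] \emph{Bakry--\'Emery criterion.} Let $\mu\propto e^{h\cdot y+y^TBy/2}\omega$, with $\lambda_{\max}(B)-\lambda_{\min}(B)+|h|/\sqrt d\le1-c$. Then $\Var_\mu f\le C\E_\mu|\nabla f|^2$, and $1$-Lipschitz functions have tails at most $2e^{-x^2/C}$ about their means. Indeed, the Ricci curvature of $\Sph$ is $1-2/d$, and the potential has Hessian $-B+d^{-1}(h\cdot y+y^TBy)I$ on tangent vectors.
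\item[(F2)] \emph{Transport inequality.} $W_2^2(\pi,\omega)\le\frac{2d}{d-2}\KL(\pi\|\omega)$.
\item[(F3)] \emph{Gaussian hypercontractivity.} $\|p_s\nu\|_{L^p(\Gamma)}^2\le N_{(p-1)s}(\nu)$ for $p\ge2$ and $(p-1)s<1$.
\item[(F4)] \emph{Gaussian concentration.} $\Gamma(B)\,\Gamma\{\operatorname{dist}(\cdot,B)>\rho\}\le e^{-\rho^2/4}$. A standard Gaussian $k\times l$ matrix has norm above $\sqrt k+\sqrt l+x$ with probability at most $e^{-x^2/2}$. Also $\P(\chi^2_k\le k-2\sqrt{kx})\le e^{-x}$.
\item[(F5)] \emph{Strassen's theorem} \citep{strassen}. Suppose $P_1(B)\le P_2\{\operatorname{dist}(\cdot,B)\le\rho\}+p$ for every closed $B$. Then some coupling of $P_1$ and $P_2$ has distance at most $\rho$ with probability at least $1-p$.
\item[(F6)] \emph{Donsker--Varadhan inequality.} $\E_{P_1}f\le\KL(P_1\|P_2)+\log\E_{P_2}e^f$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:up}]
The sample count follows from the definitions. By scaling, take $\sigma=1$.

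\emph{Level.} The second-stage data are independent of $\hat U$, so under $H_0$ their projections form a standard Gaussian $d\times r$ matrix. By (F4), with probability at least $1-2e^{-r}$,
\[
\lambda_{\max}(W)\le d(1+5\sqrt{r/d}),\qquad E\ge d^2(1-2\sqrt r/d).
\]
The test then accepts, with room for rounding errors.

\emph{Power.} First ignore rounding. Let $v_0$ be the unit vector along the projection of $u$ onto the range of $V_0$, and let $\alpha_0=u\cdot v_0$. With probability tending to one, $\alpha_0^2\in[r/2d,2r/d]$ and $\eta=\lambda(1+O(d^{-1/3}))/d$. Condition on such $V_0$ and $\eta$. The vector
\[
v_i=(1+\eta)^{-1}(I+\eta x_ix_i^T)v_{i-1}
\]
lies in the range of $V_i$. Put $\rho=\lambda^2/d$ and $\Sigma=I+\lambda uu^T$. The identity $\E|x|^2(x\cdot v)^2=(d+\lambda)v^T\Sigma v+2|\Sigma v|^2$ and Gaussian moment bounds give
\begin{align*}
\E[u\cdot v_i]&=(1+\rho+O(d^{-4/3}))\,\E[u\cdot v_{i-1}],\\
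\Var(u\cdot v_i)&\le(1+2\rho+O(d^{-4/3}))\Var(u\cdot v_{i-1})+Cd^{-2}\,\E|v_{i-1}|^2,\\
\E|v_i|^2&\le(1+\rho+O(d^{-4/3}))\,\E|v_{i-1}|^2+Cd^{-1}\,\E(u\cdot v_{i-1})^2 .
\end{align*}
We have $n_1=O(dL)$, $\alpha_0^2e^{\rho n_1}\to0$ and $d\alpha_0^2\to\infty$. Induction on $i\le n_1$ therefore gives
\[
\E[u\cdot v_i]=(1+o(1))\alpha_0e^{\rho i},\qquad \Var(u\cdot v_i)\le Ce^{2\rho i}/d,\qquad \E|v_i|^2\le2e^{\rho i}.
\]
By the inequalities of Chebyshev and Markov, with probability tending to one,
\begin{equation}\label{eq:overlap}
|\hat U^Tu|^2\ge\frac{(u\cdot v_{n_1})^2}{|v_{n_1}|^2}\ge\frac{\alpha_0^2e^{\rho n_1}}{2L}\ge cL^2\sqrt{r/d}.
\end{equation}

Every product $B$ of consecutive update matrices satisfies $\E\|B\|_F^2\le d(1+C/d)^{n_1}\le d^C$. Hence, with probability tending to one, all these products have norm at most $d^{C}$. For large $C_1$ there is then no overflow, and the stored matrix is within $1/d$ of $V_{n_1}$. This changes only the constant in \eqref{eq:overlap}.

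Finally, the best direction in the range of $\hat U$ gives $\lambda_{\max}(W)\ge(1+\lambda|\hat U^Tu|^2)\chi^2_d$. With probability tending to one, $\chi_d^2\ge d(1-\sqrt{r/d})$ and $E\le d^2(1+\sqrt{r/d})$. By \eqref{eq:overlap}, the test rejects.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
\emph{Coupling.} If $\bar P(B\mid a)>e^{-3d}$, then \eqref{eq:crude} gives $\Gamma(B)\ge2^{-S}e^{-6d}\ge e^{-2S}$. By (F4) and \eqref{eq:crude}, the points at distance more than $\sqrt{12S}$ from $B$ have $\bar P$-probability at most $e^{d-S}\le e^{-3d}$. So (F5) couples $X\sim\bar P(\cdot\mid a)$ with $X'\sim\bar P$ in such a way that $\|X-X'\|_F^2\le12S$ on an event $\mathcal E$ of probability at least $1-e^{-3d}$. On $\mathcal E$, the difference $\Delta=D-D'$ satisfies $\|\Delta\|_F^2\le CR$. Note that
\[
\ell_a\omega=\E\mu_X,\qquad \omega=\E\mu_{X'}.
\]

\emph{Part (i).} Let $\psi(t)=\log\int e^{y^T(D'+t\Delta)y/2}d\omega$. For $0\le t\le1+\beta$, the eigenvalues of $D'+t\Delta$ lie in an interval of length $(1+2\beta)(\theta+o(1))$. This is at most $1-c$ because $2\beta\lambda<1$. The tilted measure is even, so (F1) bounds its second-moment matrix by $CI$. A second use of (F1) gives
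\[
\psi''(t)=\Var(y^T\Delta y/2)\le C\E|\Delta y|^2\le C\|\Delta\|_F^2 .
\]
Consequently, on $\mathcal E$,
\[
\log\int\Big(\frac{d\mu_X}{d\mu_{X'}}\Big)^{1+\beta}d\mu_{X'}=\psi(1+\beta)-(1+\beta)\psi(1)+\beta\psi(0)\le CR .
\]
Off $\mathcal E$, the integral is at most $e^{d}$. Joint convexity of $(f,g)\mapsto f^{1+\beta}g^{-\beta}$ proves (i).

\emph{Part (ii): passing to Gaussians.} Let $G=(\zeta I-D)^{-1}$, where $\zeta\in[1,1+\|D\|]$ is chosen so that $\tr G=d$. Then $cI\preceq G\preceq CI$. Along the segment from $D'$ to $D$,
\[
\dot G=G(\Delta-\dot\zeta I)G,\qquad \dot\zeta=\tr(G^2\Delta)/\tr G^2 .
\]
Hence $\|G-G'\|_F^2\le CR$ on $\mathcal E$.

Under $N(0,G)$, we can write $|y|^2=\zeta^{-1}\chi^2_{d-m}+\xi$, where $\xi$ is independent and has variance at most $Cm$. The $\chi^2_{d-m}$ density is at least $c/\sqrt d$ within $C\sqrt d$ of its mean. So the shell $\{d\le|y|^2\le d+1\}$ has probability at least $c/\sqrt d$. Radial projection from this shell onto $\Sph$ changes both $e^{y^TDy/2}$ and $M_s$ by bounded factors. The part $\E[\mu_X\mathbf 1_{\mathcal E^c}]\le e^{-2d}\omega$ has $N_s\le1$. Therefore
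\begin{equation}\label{eq:toG}
N_s(\ell_a\omega)\le2+Cd\int\big(\E[f\mathbf 1_{\mathcal E}]\big)^2d\Gamma ,
\end{equation}
where $f$ is the $\Gamma$-density of $N(0,V)$ and $V=I+s(G-I)$. Define $f'$ and $V'$ in the same way from $X'$, and put $\phi=\E f'$. Two uses of Cauchy--Schwarz give
\begin{equation}\label{eq:CS}
\int\big(\E[f\mathbf 1_{\mathcal E}]\big)^2d\Gamma
\le\E\Big[\mathbf 1_{\mathcal E}\int\frac{f^2}{f'}\,\phi\,d\Gamma\Big]
\le\Big(\E\Big[\mathbf 1_{\mathcal E}\int\frac{f^4}{f'^3}d\Gamma\Big]\Big)^{1/2}\Big(\int\phi^3d\Gamma\Big)^{1/2}.
\end{equation}
For small $s_1$, both $V$ and $V'$ are within $1/100$ of $I$ in operator norm. The Taylor argument of part (i), applied to their inverses, gives
\[
\int f^4f'^{-3}d\Gamma\le e^{C\|V-V'\|_F^2}\le e^{CRs^2}\quad\text{on }\mathcal E.
\]

\emph{Part (ii): the factor $\phi$.} It remains to show that $\int\phi^3d\Gamma\le d^C$. By rotational invariance, $\phi(w)$ depends only on $|w|^2=d(1+x)$. Also, $\log\phi$ is $Cs$-Lipschitz in $|w|^2$. Under $N(0,V')$, the variable $|w|^2-d$ is a sum of centered $\chi_1^2$ variables with weights at most $\bar v=1+Cs$, since $\tr V'=d$. Let $J(x)=(x-\log(1+x))/2$. Chernoff's bound shows that the tail beyond $x$, on either side, is at most $e^{-dJ(x/\bar v)}$.

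For $|x|\le1/2$, a unit interval adjacent to $d(1+x)$ has $\chi^2_d$-probability at least $d^{-C}e^{-dJ(x)}$. Moreover, $J(x)-J(x/\bar v)\le Csx^2$. Thus $\phi\le d^Ce^{Csdx^2}$ for $|x|\le1/2$. The Lipschitz property extends this to
\[
\phi\le d^C\exp\{Csd\min(x^2,|x|)\}\quad\text{for all }x.
\]
Under $\Gamma$ we have $\P(|x|>t)\le2e^{-cd\min(t^2,t)}$. So $\int\phi^3d\Gamma\le d^C$ if $s_1$ is small enough. Now \eqref{eq:toG} and \eqref{eq:CS} prove (ii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:K}]
Since $K_j$ is the divergence of the law of $(y,\Pi_j)$ from $\omega\otimes Q$, it is at least $I(y;\Pi_j)$.

By symmetry, $\E_{P_y}X^TX=c_1I+c_2uu^T$. As $\Omega^c$ has probability at most $2e^{-m/2}$, we have $c_2=m\lambda+o(1)$. Hence
\[
\KL(P_y\|P_{y'})=\frac{\theta c_2}2(1-q^2)\le\frac{\theta c_2}{2d}|y-y'|^2 .
\]
Fix $\Pi_j$, and let $\pi$ be the posterior of $y$. By (F2), we can couple $y\sim\pi$ with $y'\sim\omega$ so that
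\[
\Lambda:=\E\,\KL(P_y\|P_{y'})\le(1+o(1))\frac{\eps}{1+\lambda}\KL(\pi\|\omega).
\]
Draw $X\sim P_y$, and let $a$ be the next message value. Then
\[
\E\log\ell_a(y)=\E\log\frac{P_y(a)}{P_{y'}(a)}+\E\log\ell_a(y').
\]
The first term is at most $\Lambda$ by data processing. By convexity, the law of $(y',X)$ has divergence at most $\Lambda$ from $\omega(dy')P_{y'}(dX)$. So (F6) gives
\[
\beta\,\E\log\ell_a(y')\le\Lambda+\log\sum_a\bar P(a)\int\ell_a^{1+\beta}d\omega\le\Lambda+CR .
\]
Here we used Lemma~\ref{lem:one}(i) for common values and \eqref{eq:crude} for rare ones. The choice of $\beta$ ensures that $(1+1/\beta)/(1+\lambda)<2$. Averaging over $\Pi_j$ yields
\[
K_{j+1}\le(1+\varkappa\eps)K_j+CR
\]
for some $\varkappa\in(1,2)$. Since $K_0=0$, the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rep}]
The posterior is $\mu\propto e^{h\cdot y+y^TDy/2}\omega$, with $h=\sqrt s\,w/(1-s)$. Let $\Xi$ be the orthogonal projection onto the row space of $X$. Recall that $\sqrt s\le L^{-3/2}=o(\eps)$ and that $z$ is independent of $X$. Outside an event of probability at most $Ce^{-cd/L^3}$,
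\begin{equation}\label{eq:good}
|h|^2\le sd(1+o(\eps)),\qquad|\Xi h|^2\le sm(1+o(1)),\qquad\E_\mu[y^TDy]\ge\lambda m(1-o(1)).
\end{equation}
The first two bounds follow from (F4), and the first makes (F1) applicable to $\mu$. For the third, note that before conditioning on $\Omega$, the variable $y^{*T}Dy^*$ has law $\lambda\chi_m^2$. It therefore exceeds $\lambda m(1-1/L)$ outside an event of the stated probability. Given $(w,X)$, the point $y^*$ has law $\mu$. By (F1), $y^TDy$ is within $C\sqrt d=o(m)$ of its $\mu$-mean with probability at least $1/2$. This gives the third bound.

Assume \eqref{eq:good}, and let $\bar y=\E_\mu y$. The spherical Laplacian of $y$ is $-(1-1/d)y$. Integration by parts on $\Sph$ therefore gives
\[
h+D\bar y=\E_\mu[\varphi(y)\,y],\qquad\varphi(y)=1-\frac1d+\frac{h\cdot y+y^TDy}d .
\]
The function $\varphi$ is $3/\sqrt d$-Lipschitz. By (F1), the right side equals $\zeta\bar y+e$, where $\zeta=\E_\mu\varphi$ and $|e|\le C/\sqrt d$. By \eqref{eq:good}, $\zeta\ge\zeta_0$ for some $\zeta_0=1+\lambda m/d-o(\eps)$.

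The matrix $D$ vanishes on the kernel of $\Xi$, and $1-\|D\|\ge(1+\lambda)^{-1}-o(1)$. Hence
\begin{align*}
|\bar y|^2&\le\zeta_0^{-2}|h|^2+\big((1+\lambda)^2-1+o(1)\big)|\Xi h|^2+C\\
&\le sd\Big(1-\frac{2\lambda m}d+\frac{(2\lambda+\lambda^2)m}d+o(\eps)\Big)+C\ \le\ s'd+C .
\end{align*}
Apply (F1) first in $y$ and then in $y'$. It shows that $|y\cdot y'-|\bar y|^2|>dx$ has probability at most $4e^{-cdx^2}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:prop}]
We use induction on $j$, with the hypothesis
\begin{equation}\label{eq:IH}
\E_QN_x(\nu_j)\le\exp(b_j+A_jx^2),\qquad0\le x\le s_1 .
\end{equation}
For $j=0$, this is Lemma~\ref{lem:one}(ii) for a constant message. The conclusion of the lemma for $j$ implies \eqref{eq:IH} for $j+1$, because $\nu_{j+1}\le\ell_a\nu_j$ for common $a$ and $\nu_{j+1}=0$ otherwise. The constants $C$ below do not depend on $C_2$.

\emph{Step 1: observing the whole block.} Let $s\le s_*$. Let $f$ be the $\omega$-density of the posterior in Lemma~\ref{lem:rep}. The pair $(y,y')$ has density
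\[
\mathcal P(y,y')=\E[f(y)f(y')]=\E[f(y')\mid y^*=y]
\]
with respect to $\omega\otimes\omega$, and this density depends only on $q$. We claim that
\begin{equation}\label{eq:step1}
\mathcal R(s):=\E_Q\iint\mathcal P\,d\nu_j\,d\nu_j\le d^C\exp\{b_j+A_j(1+(2+\delta)\eps)s^2\}.
\end{equation}

We first bound $\mathcal P$ pointwise. The event $|w|>5\sqrt d$ contributes at most $1$ to $\E[f(y')\mid y^*=y]$. This follows from $f\le\exp(d/2+4\sqrt{sd}\,|w|)$ and (F4). On the complementary event, $\log f$ is $2\sqrt d$-Lipschitz. The remaining contribution thus varies by a bounded factor when $q$ varies by $1/d$ within $[-1/2,1/2]$.

For $x\le s_1$, each of the two bands forming $\{x\le|q|<x+1/d\}$ has $\omega\otimes\omega$-measure at least $cd^{-1/2}(1-x^2)^{d/2}$. On these bands, therefore,
\[
\mathcal P\le1+C\sqrt d\,(1-x^2)^{-d/2}\,U(x).
\]
Since $\nu_j$ is even, \eqref{eq:mehler} gives
\[
(\nu_j\otimes\nu_j)(|q|\ge x)\le2(1-x^2)^{d/2}N_x(\nu_j).
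\]
Sum over the multiples $x$ of $1/d$ in $[0,s_1]$. For $|q|>s_1$, use $\nu_j\le e^{k_j}\omega$ instead. With \eqref{eq:IH}, we obtain
\[
\mathcal R(s)\le e^{b_j}+d^C\max_{x\le s_1}e^{b_j+A_jx^2}U(x)+e^{2k_j}U(s_1).
\]
By \eqref{eq:AT}, both $e^{2k_j}U(s_1)$ and $e^{A_j-d/L^5}$ are at most $1$. Also $A_j(1+4/(\delta\eps))=o(d)$, so Young's inequality gives
\[
A_jx^2-cd(x-s')_+^2\le A_j(1+\delta\eps/4)s'^2\le A_j(1+(2+\delta)\eps)s^2 .
\]
Lemma~\ref{lem:rep} now proves \eqref{eq:step1}.

\emph{Step 2: compressing the block.} Put $F_a=p_s(\ell_a\nu_j)$ and $B_a=p_s(\ell_a\omega)$. Fix $\Pi_j$, and let $g=d\nu_j/d\omega$. In the experiment of Lemma~\ref{lem:rep}, the pair $(a,w)$ has density $\bar P(a)B_a(w)$, and $F_a/B_a=\E[g(y^*)\mid a,w]$. Jensen's inequality gives
\begin{equation}\label{eq:dpi}
\sum_a\bar P(a)\int\frac{F_a^2}{B_a}d\Gamma\le\E\big(\E[g(y^*)\mid X,w]\big)^2=\iint\mathcal P\,d\nu_j\,d\nu_j .
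\end{equation}
Let $\kappa=L^{-2}$. Write $F_a^2=(F_a^2/B_a)^{1-\kappa}F_a^{2\kappa}B_a^{1-\kappa}$, and apply H\"older's inequality with exponents $1/(1-\kappa)$, $2/\kappa$ and $2/\kappa$:
\[
N_s(\ell_a\nu_j)\le\Big(\int\frac{F_a^2}{B_a}d\Gamma\Big)^{1-\kappa}\|F_a\|_4^{2\kappa}\,\|B_a\|_{2/\kappa}^{1-\kappa}.
\]
By (F3), $\|F_a\|_4^2\le N_{3s}(\ell_a\nu_j)$. Since $2s/\kappa\le s_1$, (F3) and Lemma~\ref{lem:one}(ii) give $\|B_a\|_{2/\kappa}\le d^Ce^{CRL^4s^2}$ for common $a$. Average over $\Pi_j$ and common $a$, using H\"older's inequality and \eqref{eq:dpi}. The result is
\begin{equation}\label{eq:rec}
\mathcal N(s)\le d^Ce^{CRL^4s^2}\,\mathcal R(s)^{1-\kappa}\,\mathcal N(3s)^\kappa,\qquad s\le s_* .
\end{equation}

\emph{Step 3: closing the recursion.} For all $s\le s_1$, the bound $\nu_j\le e^{k_j}\omega$ and Lemma~\ref{lem:one}(ii) give
\[
\log\mathcal N(s)\le2k_j+CR+CL\le A_js_*^2+CL .
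\]
So $\Psi=\sup_{s\le s_1}\{\log\mathcal N(s)-A_{j+1}s^2\}$ is bounded above, and the supremum over $[s_*,s_1]$ is at most $CL$. For $s\le s_*$, \eqref{eq:step1} and \eqref{eq:rec} bound $\log\mathcal N(s)-A_{j+1}s^2$ by
\[
(1-\kappa)b_j+CL+\kappa\Psi+s^2\Big[A_j(1+(2+\delta)\eps)+9\kappa A_{j+1}+CRL^4-A_{j+1}\Big].
\]
The bracket is negative, because $A_{j+1}\ge A_j(1+(2+2\delta)\eps)$, $\kappa=o(\eps)$ and $\eps A_j\ge cRL^{10}$. It follows that $\Psi\le b_j+CL$. This is at most $b_{j+1}$ for large $C_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
Run the algorithm on the original, unconditioned spiked stream. At the end of each block, kill the process if the block is outside $\Omega$ or if $(y,\Pi_j)$ does not survive. Since $\E(\log g_j)_+\le K_j+1$, Lemma~\ref{lem:K} and Markov's inequality give $\P(\log g_j>k_j)\le C/L^3$. As $T\le L^2$, the process is killed with probability $o(1)$. Below, $\tilde\E$ denotes expectation restricted to the event that the process has not been killed so far.

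\emph{Step 1: the posterior is nearly isotropic.} Fix a time $i$ with $jm\le i<(j+1)m$. Let $\hat\nu$ be the posterior of $y$ given $(\Pi_j,Z_i)$ and that the process has not been killed. Put $s_0=d^{-1/2+\tau/2}$, so that $A_Ts_0^2\le1$. We claim that
\begin{equation}\label{eq:iso}
\tilde\E\iint\Big(q^2-\frac1d\Big)d\hat\nu\,d\hat\nu\le CL^6d^{-1-\tau},\qquad
\tilde\E\,(\hat\nu\otimes\hat\nu)(|q|>2s_0)\le e^{-d^\tau/3}.
\end{equation}

To prove this, we may condition block $j+1$ on $\Omega$ and discard rare values of the message $Z_i$. This changes the joint measure of $(y,\Pi_j,Z_i)$ by at most $e^{-cm}$ in total variation. The map $\nu\mapsto\nu\otimes\nu/\nu(\Sph)$ is $3$-Lipschitz in total variation, so the left sides of \eqref{eq:iso} change by $O(e^{-cm})$.

After this change, the joint measure is $\P(\Omega)^jQ(\Pi_j)\bar P(a)\ell_a\nu_j$. The posterior $\hat\nu$ is $\ell_a\nu_j$ normalized, and it is even. Lemma~\ref{lem:prop} and Jensen's inequality give
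\begin{equation}\label{eq:sqrt}
\tilde\E\,N_{s_0}(\hat\nu)^{1/2}\le\mathcal N(s_0)^{1/2}\le e^{CL^3}.
\end{equation}
By \eqref{eq:mehler}, $(\hat\nu\otimes\hat\nu)(|q|>2s_0)\le2N_{s_0}(\hat\nu)e^{-ds_0^2}$. A probability is at most its square root, so \eqref{eq:sqrt} proves the second claim.

For the first claim, let $H=\int yy^Td\hat\nu-I$. This matrix is traceless, and
\[
\iint(q^2-1/d)\,d\hat\nu\,d\hat\nu=\|H\|_F^2/d^2 .
\]
A noisy copy with parameter $s_0$ has second-moment matrix $I+s_0H$. If $H\ne0$, apply (F6) to the function $w^THw/(4\|H\|_F)$, whose exponential has $\Gamma$-mean at most $e$. This gives
\[
s_0\|H\|_F/4\le1+\KL\big((p_{s_0}\hat\nu)\Gamma\,\|\,\Gamma\big)\le1+\log N_{s_0}(\hat\nu).
\]
By \eqref{eq:sqrt}, $\tilde\E(1+\log N_{s_0}(\hat\nu))^2\le CL^6$. This proves the first claim.

\emph{Step 2: the next sample is nearly null.} Let $P^u=N(0,I+\lambda uu^T)$. We show that every probability measure $\hat\nu$ satisfies
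\begin{equation}\label{eq:onesample}
\KL\Big(\int P^ud\hat\nu\,\Big\|\,Q_0\Big)\le C\iint\Big(q^2-\frac1d\Big)d\hat\nu\,d\hat\nu+Cs_0^4+Ce^{L^2/2}(\hat\nu\otimes\hat\nu)(|q|>2s_0).
\end{equation}
Let $\lambda'=\lambda/(1+\lambda/d)$ and $\Delta_u=\lambda'(uu^T-I/d)$. For $|q|\le2s_0$, Gaussian integration gives
\[
\int\frac{dP^u}{dQ_0}\frac{dP^{u'}}{dQ_0}\,dQ_0=\det(I-\Delta_u\Delta_{u'})^{-1/2}=1+\frac{\lambda'^2}2\Big(q^2-\frac1d\Big)+O(q^4+d^{-2}).
\]
The expansion is obtained by splitting $\Real^d$ into the span of $u,u'$ and its orthogonal complement.

We also have $dP^u/dQ_0\le Ce^{(x\cdot u)^2/2}$. Write $P^u$ as the mixture of its conditional laws on $\{|x\cdot u|\le L\}$ and on the complement. The complement has probability at most $e^{-cL^2}$, independently of $u$. By convexity it contributes $O(d^{-2})$ to the divergence. For the main part, bound the divergence by the $\chi^2$-divergence. Its pair integrand is controlled by the last display when $|q|\le2s_0$, and is at most $Ce^{L^2/2}$ in all cases. This proves \eqref{eq:onesample}.

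Since $\tau\le1/4$, \eqref{eq:iso} and \eqref{eq:onesample} give
\begin{equation}\label{eq:gain}
\tilde\E\,\KL\Big(\int P^ud\hat\nu\,\Big\|\,Q_0\Big)\le CL^6d^{-1-\tau}.
\end{equation}

\emph{Step 3: summing over time.} Let $\varphi(t)=t\log t-t+1$ for $t\ge1$, and $\varphi(t)=0$ for $0\le t\le1$. This function is convex and nondecreasing, and $t\log t-\varphi(t)$ is also convex. Hence, for any $\xi\ge0$ with mean one,
\begin{equation}\label{eq:phi}
\E\varphi(t\xi)\le\varphi(t)+t\,\E[\xi\log\xi].
\end{equation}
Let $\pi_i$ be the subprobability law of $Z_i$ in the killed process, and let $\pi_i^0$ be the law of $Z_i$ under the null. Put
\[
\Phi_i=\sum_z\pi^0_i(z)\,\varphi\big(\pi_i(z)/\pi^0_i(z)\big),\qquad\Phi_0=0 .
\]
Neither killing nor applying the transition map increases this divergence. By \eqref{eq:phi}, appending $x_{i+1}$ to the state increases it by at most the expected divergence from $Q_0$ of the conditional law of $x_{i+1}$ given $Z_i$. By convexity, conditioning also on $\Pi_j$ only increases that quantity. So \eqref{eq:gain} gives
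\[
\Phi_n\le CnL^6d^{-1-\tau}=o(1).
\]
Jensen's inequality shows that $\varphi\big(1+\sum_z(\pi_n-\pi^0_n)_+\big)\le\Phi_n$. Thus $\sum_z(\pi_n-\pi^0_n)_+\to0$. Adding the probability of killing bounds the total variation distance. All estimates are uniform over deterministic algorithms, so we may average over the seed.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
\emph{Lower bound.} Let $n=\lfloor(1-\delta)n_*\rfloor$. As in \citet{lai}, there is a multiple $t$ of $n$ with $\P_\infty(\mathcal T>t)>0$ and
\[
\P_\infty(\mathcal T\le t+n\mid\mathcal T>t)\le n/\gamma\le CL/d .
\]
Otherwise, summing a geometric series would give $\E_\infty\mathcal T<\gamma$.

Condition on $\mathcal T>t$. The seed and the state at time $t$ are independent of $u$ and of later noise. So an alarm within the next $n$ samples defines a randomized $(S+1)$-bit test. The likelihood ratio of $Q_0^{\otimes n}$ with respect to $N(0,I)^{\otimes n}$ has second moment
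\[
(1-\lambda^2/d^2)^{-nd/2}\le d^{1/4+o(1)}.
\]
By Cauchy--Schwarz, the test rejects with probability $o(1)$ under $Q_0$. By Theorem~\ref{thm:low}, it also rejects with probability $o(1)$ under a uniformly random spike. For some $u$, the conditional delay is therefore at least $(1-o(1))n$.

\emph{Upper bound.} Use the test of Section~\ref{sec:test} with memory $\delta S/3$. Its length is $n'=(1+o(1))n_*$, and its rank satisfies $r\ge cS/(dL)\gg\log\gamma$. Start a new copy every $\lceil\delta n'\rceil$ samples, and raise an alarm when any copy rejects. At most $2/\delta$ copies are active at once.

A union bound gives $\P_\infty(\mathcal T\le k)\le2ke^{-r}$ for every $k$, so $\E_\infty\mathcal T\ge ce^r\ge\gamma$. After the change, a new copy starts within $\lceil\delta n'\rceil$ samples. Copies that use disjoint post-change data reject independently, each with probability $1-o(1)$. Hence $\mathcal D(\mathcal T)\le(1+\delta+o(1))n_*$. Letting $\delta\downarrow0$ in both bounds completes the proof.
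\end{proof}

\begin{thebibliography}{99}\small
\bibitem[Baik et al.(2005)]{bbp} Baik, J., G. Ben Arous, and S. P\'ech\'e. 2005. Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. \emph{Ann. Probab.} 33.
\bibitem[Bakry et al.(2014)]{bgl} Bakry, D., I. Gentil, and M. Ledoux. 2014. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer.
\bibitem[Ben Arous et al.(2021)]{bgj} Ben Arous, G., R. Gheissari, and A. Jagannath. 2021. Online stochastic gradient descent on non-convex losses from high-dimensional inference. \emph{J. Mach. Learn. Res.} 22.
\bibitem[Dagan and Shamir(2018)]{ds} Dagan, Y., and O. Shamir. 2018. Detecting correlations with little memory and communication. \emph{COLT}.
\bibitem[Dudeja and Hsu(2024)]{dh} Dudeja, R., and D. Hsu. 2024. Statistical-computational trade-offs in tensor PCA and related problems via communication complexity. \emph{Ann. Statist.} 52.
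\bibitem[Jain et al.(2016)]{jain} Jain, P., C. Jin, S. Kakade, P. Netrapalli, and A. Sidford. 2016. Streaming PCA: Matching matrix Bernstein and near-optimal finite sample guarantees for Oja's algorithm. \emph{COLT}.
\bibitem[Johnstone(2001)]{johnstone} Johnstone, I. M. 2001. On the distribution of the largest eigenvalue in principal components analysis. \emph{Ann. Statist.} 29.
\bibitem[Kapralov and Krachun(2019)]{kk} Kapralov, M., and D. Krachun. 2019. An optimal space lower bound for approximating MAX-CUT. \emph{STOC}.
\bibitem[Lai(1998)]{lai} Lai, T. L. 1998. Information bounds and quick detection of parameter changes in stochastic systems. \emph{IEEE Trans. Inform. Theory} 44.
\bibitem[Lee et al.(2025)]{lee} Lee, J., Y. Xie, Y. Park, J. Hindes, I. B. Schwartz, and C. Priebe. 2025. Multi-rank subspace change-point detection with application in monitoring robotic swarms. arXiv:2506.18562.
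\bibitem[Lelarge and Miolane(2019)]{lm} Lelarge, M., and L. Miolane. 2019. Fundamental limits of symmetric low-rank matrix estimation. \emph{Probab. Theory Related Fields} 173.
\bibitem[Lorden(1971)]{lorden} Lorden, G. 1971. Procedures for reacting to a change in distribution. \emph{Ann. Math. Statist.} 42.
\bibitem[Marton(1986)]{marton} Marton, K. 1986. A simple proof of the blowing-up lemma. \emph{IEEE Trans. Inform. Theory} 32.
\bibitem[Mitliagkas et al.(2013)]{mcj} Mitliagkas, I., C. Caramanis, and P. Jain. 2013. Memory limited, streaming PCA. \emph{NeurIPS}.
\bibitem[Oja(1982)]{oja} Oja, E. 1982. Simplified neuron model as a principal component analyzer. \emph{J. Math. Biol.} 15.
\bibitem[Onatski et al.(2013)]{omh} Onatski, A., M. Moreira, and M. Hallin. 2013. Asymptotic power of sphericity tests for high-dimensional data. \emph{Ann. Statist.} 41.
\bibitem[Paul(2007)]{paul} Paul, D. 2007. Asymptotics of sample eigenstructure for a large dimensional spiked covariance model. \emph{Statist. Sinica} 17.
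\bibitem[Perry et al.(2018)]{perry} Perry, A., A. Wein, A. Bandeira, and A. Moitra. 2018. Optimality and sub-optimality of PCA I: Spiked random matrix models. \emph{Ann. Statist.} 46.
\bibitem[Polyanskiy and Wu(2016)]{pw} Polyanskiy, Y., and Y. Wu. 2016. Wasserstein continuity of entropy and outer bounds for interference channels. \emph{IEEE Trans. Inform. Theory} 62.
\bibitem[Price and Xun(2024)]{px} Price, E., and Z. Xun. 2024. Spectral guarantees for adversarial streaming PCA. \emph{FOCS}.
\bibitem[Simchowitz et al.(2018)]{ser} Simchowitz, M., A. El Alaoui, and B. Recht. 2018. Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. \emph{STOC}.
\bibitem[Strassen(1965)]{strassen} Strassen, V. 1965. The existence of probability measures with given marginals. \emph{Ann. Math. Statist.} 36.
\bibitem[Xie et al.(2020)]{xxm} Xie, L., Y. Xie, and G. V. Moustakides. 2020. Sequential subspace change point detection. \emph{Sequential Anal.} 39.
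\end{thebibliography}

\end{document}
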